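\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\D}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title{Classification of free algebras of automorphic forms for cocompact subgroups of $O(n,2)$ where $n\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all cocompact discrete subgroups of $O^+(n,2)$, $n\geq 3$, whose algebra of automorphic forms is free. Up to conjugacy there are exactly twelve of them. All are defined over $\Q(\sqrt5)$, and for each of them we find the weights of the generators.
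\end{abstract}

\section*{Introduction}

Consider a real quadratic form $Q$ of signature $(n,2)$, $n\geq3$, and put $(x,y)=Q(x+y)-Q(x)-Q(y)$. Let $\D^\bullet$ be one of the two components of the cone
$$\{z\in\C^{n+2};\ Q(z)=0,\ (z,\bar z)<0\}.$$
Its projectivization $\D$ is the domain of type IV, and its stabilizer in $O(n,2)$ is denoted by $O^+(n,2)$. Throughout, $\Gamma$ is a discrete cocompact subgroup of $O^+(n,2)$.

\begin{definition}
An automorphic form of weight $k\in\mathbb Z$ for $\Gamma$ is a $\Gamma$-invariant holomorphic function $f$ on $\D^\bullet$ with $f(tz)=t^{-k}f(z)$. These forms make up a graded algebra $A(\Gamma)$, which is called free if it is a polynomial algebra.
\end{definition}

The problem of finding the groups with a free algebra of automorphic forms is the infinite analogue of the Shephard--Todd--Chevalley classification \cite{vin}. It has been studied for groups defined over $\Q$, where one can use cusps and Fourier expansions \cite{vs,stu,wang,lw}. We solve it in the cocompact case.

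Let $c$ be the Chern form of the line bundle of forms of weight one. For a $\Gamma$-invariant divisor $Z$ in $\D$ and a torsion-free subgroup $\Gamma'$ of finite index put
$$\Vol(\Gamma)=\frac1{[\Gamma:\Gamma']}\int_{\Gamma'\backslash\D}c^n,\qquad K(Z)=\int_{\Gamma'\backslash Z}c^{n-1}\Big/\int_{\Gamma'\backslash\D}c^n .$$
We call $K(Z)$ the weight of $Z$, because the divisor of a form of weight $k$ has weight $k$. By $K(\Gamma)$ we denote the weight of the union of the mirrors $e^\perp$ of all reflections $r_e\in\Gamma$. The following necessary conditions are essentially known.

\begin{theorem}[cf. \cite{vin,ai,wang}]\label{nec}
If $A(\Gamma)$ is free with generators of weights $k_0,\dots,k_n$, then $\Gamma$ is generated by reflections,
\begin{equation}\label{basic}
\Vol(\Gamma)\cdot k_0\cdots k_n=1,\qquad K(\Gamma)=n+k_0+\dots+k_n,
\end{equation}
and $2K(Z)\in\mathbb Z$ for every $\Gamma$-invariant divisor $Z$.
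\end{theorem}

Indeed, $\Gamma\backslash\D^\bullet=\C^{n+1}\setminus\{0\}$ is smooth and simply connected, which gives the first statement. The two equalities come from the growth of the Hilbert function and from the Jacobian of the generators. Finally, the image of an irreducible component of $Z$ in $\C^{n+1}$ is given by one equation, which vanishes on this component to order 1 or 2.

Now we describe the groups. A quadratic space over a totally real field $F\subset\mathbb R$ is called \emph{admissible} if it has signature $(m,2)$ for the given embedding and is positive definite for the others. Its determinant is $\prod Q(e_i)$ modulo squares, where $e_i$ is an orthogonal basis. The spinor norm $\theta$ is normalized by $\theta(r_e)=Q(e)$.

Let $F=\Q(\sqrt5)$, $\eps=\frac{1+\sqrt5}2$, $\OO=\mathbb Z[\eps]$, and let $\delta\in\OO$ be totally positive and square-free. We denote by $L_{n,\delta}$ an $\OO$-lattice in an admissible space of dimension $n+2$ and determinant $\delta$ with the following completions. Here $U$ is the hyperbolic plane and $u_v$ are units.\\
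1) For $n=3$ we require that $\delta$ has an odd number of prime factors. Then $L_v=U^2\oplus\langle\delta\rangle$ if $v\nmid\delta$, and $L_v=U\oplus\Nm\oplus\langle u_v\delta\rangle$ if $v\mid\delta$, where $\Nm$ is the norm form of the unramified quadratic extension of $\OO_v$.\\
2) For $n=4$ we put $E=F(\sqrt{-\delta})$. Then $L_v=U^2\oplus u_v\Nm$, where $\Nm$ is the norm form of $\OO_E\otimes\OO_v$, and $u_v$ is a non-norm for an odd number of $v$.

The parity conditions are exactly the conditions of existence given by Hilbert reciprocity. These lattices are maximal. Since $F$ has narrow class number one, each is unique in its genus by strong approximation. So $L_{n,\delta}$ is determined by $\delta$ if $n=3$, or if only one prime ramifies in $E/F$. Let $\Gamma_{n,\delta}$ be the kernel of $\theta$ in $O(L_{n,\delta})$.

\begin{theorem}\label{exist}
The algebras of automorphic forms of the following twelve groups are free, with generators of the indicated weights.
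\begin{center}
\begin{tabular}{|l|l||l|l|}
\hline
$n=3$ & weights & $n=4$ & weights\\
\hline
$\Gamma_{3,2}$ & $3,4,8,10$ & $\Gamma_{4,1}$ & $2,4,6,8,10$\\
$O^+(L_{3,2})$ & $4,6,8,10$ & $O^+(L_{4,1})$ & $4,4,6,8,10$\\
$\Gamma_{3,2+\eps}$ & $3,4,5,10$ & $\Gamma_{4,2+\eps}$ & $3,8,10,15,20$\\
$\Gamma_{3,3}$ & $3,3,4,5$ & $\Gamma_{4,3}$ & $3,4,9,10,15$\\
$\Gamma_{3,3+\eps},\ \Gamma_{3,4-\eps}$ & $2,3,4,5$ & $\Gamma_{4,6+\eps},\ \Gamma_{4,7-\eps}$ & $2,3,3,4,5$\\
\hline
\end{tabular}
\end{center}
\end{theorem}

The numbers $\delta$ in the table have norms $N(\delta)=4,5,9,11$ for $n=3$ and $N(\delta)=1,5,9,41$ for $n=4$.

\begin{theorem}\label{main}
Let $\Gamma\subset O^+(n,2)$, $n\geq3$, be a discrete cocompact subgroup with a free algebra $A(\Gamma)$. Then $\Gamma$ is conjugate in $O(n,2)$ to exactly one of these twelve groups.
\end{theorem}

The plan of the proof is as follows. As in Stuken's work on Hilbert modular forms \cite{stu}, we compute $K(\Gamma)$ arithmetically and compare it with (\ref{basic}). For theorem \ref{exist} we do not construct the generators. We show that the value of $K(\Gamma)$, together with upper bounds for the eigenspaces of elements of finite order, forces the algebra to be free. For theorem \ref{main} we use that $\Vol(\Gamma)$ has numerator 1, as Prasad and Yeung did for fake projective planes \cite{py}. This determines the field. The weight of the mirrors then determines the lattice, and the congruence subgroup property reduces the question about subgroups of finite index to a few finite groups.

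The special values of zeta and $L$-functions quoted below are rational numbers with explicitly bounded denominators \cite{dr}. So each of them can be checked from the functional equation and a finite Euler product.

\section*{A criterion of freeness}

In this section we allow $n=2$ as well. Let $A=A(\Gamma)$, so that $\mathrm{Spec}\,A$ without its vertex is $\Gamma\backslash\D^\bullet$. Let $\zeta_m$ be a primitive $m$-th root of unity, and let $a(m)$ be the dimension of its fixed locus in $\mathrm{Spec}\,A$. Thus $a(m)$ is the largest dimension of the sets
$$\{z\in\D^\bullet;\ \gamma z=\zeta_mz\},\qquad\gamma\in\Gamma,$$
and $a(m)=0$ if they are all empty. For a free algebra $a(m)$ is the number of weights divisible by $m$, as in Springer's theory of finite reflection groups \cite{spr}. We write $H_M$ for the Hilbert series of a graded module $M$, and $\omega_B$ for the canonical module of $B$.

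\begin{lemma}[cf. \cite{abs}]\label{pole}
If $M$ is a finitely generated graded $A$-module, then the pole of $H_M$ at $\zeta_m$ has order at most $a(m)$.
\end{lemma}
\begin{proof}
The fixed locus is cut out by finitely many elements of degrees not divisible by $m$. Add $a(m)$ homogeneous elements so that the only common zero is the vertex. If $d_i$ are the degrees of all these elements, the Koszul complex shows that $H_M\prod(1-t^{d_i})$ is a Laurent polynomial. At most $a(m)$ of the factors vanish at $\zeta_m$.
\end{proof}

\begin{lemma}\label{kv}
Let $B$ be a finitely generated normal positively graded domain, $B_0=\C$, $\dim B\geq2$. Then $\omega_B$ has a nonzero graded submodule $M$ such that the rational function $H_M$ has degree at most $0$.
\end{lemma}
\begin{proof}
After rescaling the grading, $B=\bigoplus H^0(Y,\lfloor jC\rfloor)$ and $\omega_B=\bigoplus H^0(Y,K_Y+\lceil jC\rceil)$, where $C$ is an ample $\Q$-divisor on $Y=\mathrm{Proj}\,B$ \cite{wat}. Take a log resolution $\pi:Y'\to Y$ and put
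$$M=\bigoplus_{j>0}H^0(Y',K_{Y'}+\lceil j\pi^*C\rceil).$$
By the Kawamata--Viehweg vanishing theorem $\dim M_j$ is an Euler characteristic for every $j>0$. So it is given by one quasi-polynomial for all $j>0$, which means that $\deg H_M\leq0$.
\end{proof}

The proof of the next lemma is modelled on the Kobayashi--Ochiai characterization of projective space \cite{ko}.

\begin{lemma}\label{crit}
Let $k_0\leq\dots\leq k_n$ be the weights listed in theorem \ref{exist} for one of the groups $\Gamma_{n,\delta}$, or the weights $3,4,5$ if $n=2$. Assume that $K(\Gamma)=n+\sum k_i$, and that for every $m\geq2$ the number $a(m)$ is at most the number of $k_i$ divisible by $m$. Then $A$ is free with generators of weights $k_i$.
\end{lemma}
\begin{proof}
Put $w=\sum k_i$ and $\Pi=\prod(1-t^{k_i})$. By lemma \ref{pole}, $H_M\Pi$ is a Laurent polynomial for every finitely generated graded module $M$.

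The part of degree $j$ of $\omega_A$ is the space of forms of weight $j+n$ with character $\det$. Such forms vanish on all mirrors, so they are zero for $j<w$. For the submodule $M\subset\omega_A$ from lemma \ref{kv} it follows that $H_M\Pi$ is a nonzero constant multiple of $t^w$. Hence $M$ contains a form $J$ of weight $K(\Gamma)$. Its divisor must be exactly the union of the mirrors. Therefore
$$M=\omega_A=AJ\cong A(-w),\qquad H_A=1/\Pi .$$
Kodaira's vanishing theorem on a smooth finite cover shows that the local cohomology $H^i_{\mathfrak m}$, $2\leq i\leq n$, of $A$ vanishes in negative degrees, and that of $\omega_A$ vanishes in positive degrees. Since $\omega_A\cong A(-w)$, it vanishes in all degrees. So the normal ring $A$ is Cohen--Macaulay and Gorenstein.

Put $R_0=A$. For $1\leq j\leq n-1$ choose $f_{j-1}\in A$ of weight $k_{j-1}$ which is nonzero in $R_{j-1}$, and put $R_j=R_{j-1}/(f_{j-1})$. We prove by induction that $R_j$ is a normal domain. Since $R_{j-1}$ is a domain, $R_j$ is Gorenstein,
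$$H_{R_j}=\prod_{i\geq j}(1-t^{k_i})^{-1},\qquad\omega_{R_j}\cong R_j(s-w),\qquad s=k_0+\dots+k_{j-1}.$$
Let $B$ be the normalization of an irreducible component of $R_j$. Then $\omega_B\subset\omega_{R_j}$, and the submodule from lemma \ref{kv} corresponds to a nonzero ideal $\mathfrak a\subset R_j$. If $\mathfrak a=R_j$, then $R_j$ is a $B$-module, so $R_j=B$ as required.

Assume $\mathfrak a\neq R_j$. Then $G=H_{\mathfrak a}\Pi$ is a nonzero polynomial of degree at most $s$, and its lowest term has degree $e\geq k_j$. It is divisible by $(1-t)^j$, so by Descartes' rule its coefficients change sign at least $j$ times. But for $j=1$ it is a monomial. For $j=2$ we have $s\leq e+k_0$, and the coefficients in degrees less than $e+k_0$ are nonnegative, so there is at most one change of sign. For $j=3$ the four systems of weights, in the order of the table, give
\begin{gather*}
G=xt^8+(y-x)t^{10}-(x+y)t^{12},\qquad G=xt^{15}-xt^{18}+yt^{20},\\
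G=xt^{10}-xt^{13}-xt^{14}+yt^{15},\qquad G=xt^4+yt^5-xt^6-(2x+y)t^7+zt^8
\end{gather*}
with $x,y\geq0$. There are at most two changes of sign. This contradiction completes the induction.

In $R_{n-1}$ choose $f\neq0$ of degree $k=k_{n-1}$ and $g\notin\C[f]$ of degree $l=k_n>k$. If they were algebraically dependent, then $g^k/f^l$ would be constant, so $g/f$ would be integral over $R_{n-1}$. It would then lie in $R_{n-1}$ and have degree less than $l$, so it would lie in $\C[f]$, which is impossible. Comparing Hilbert series we get $R_{n-1}=\C[f,g]$. Thus $A$ is generated by $n+1$ elements of weights $k_i$.
\end{proof}

\section*{Reflections}

In this section and the next one $F=\Q(\sqrt5)$, $L=L_{n,\delta}$ and $V=L\otimes F$. The letter $v$ denotes a prime of $F$, and $q=4,5,9,11,19,\dots$ is its norm. We notice that the squares of odd elements modulo 4 are $1$, $1+\eps$ and $2+3\eps$.

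The \emph{kernel} of $L/vL$ is the set of vectors $x$ with $(x,L)\equiv Q(x)\equiv0\pmod v$. It has dimension at most 1. It is nonzero exactly when $v\mid\delta$ (for $n=3$) or $v$ ramifies in $E$ (for $n=4$), and we call such primes \emph{bad}. Let $\bar L_v$ be the quotient of $L/vL$ by the kernel.

A \emph{root} is a primitive vector $e$ with $r_e\in O^+(L)$. Then $a=Q(e)$ is totally positive and $e/a\in L^\vee$. Since $L$ is maximal, $a$ is square-free, and only bad primes divide it. We consider $a$ up to squares of units. The root is \emph{short} if $a=1$, and \emph{long} otherwise. Let $K_a$ be the weight of the union of the mirrors of the roots with $Q(e)=a$. The Siegel--Weil formula for the degrees of special divisors \cite{kud,bru} gives
\begin{equation}\label{siegel}
K_a=\frac{(2\pi)^{n+2}\,N(a)^{-n/2}}{2\,\bigl(\frac n2\,!\bigr)^2\;5^{(n+1)/2}\,|L^\vee/L|^{1/2}}\prod_v\alpha_v .
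\end{equation}
Here $\alpha_v$ is the local density of the vectors $x\in L_v^\vee\cap a^{-1}L_v$ with $Q(x)=1/a$, and the measure is normalized by $\vol(L_v)=1$. If $L_v=U^2\oplus M$, then counting $2\times2$ matrices with a given determinant we get
\begin{equation}\label{dens}
\alpha_v=(1-q^{-2})\sum_{j\geq0}q^{-j}\,\vol\{y\in M^\vee\cap a^{-1}M;\ Q(y)\equiv1/a\bmod v^j\}.
\end{equation}

\subsection*{Reflections, $n=3$}

\begin{lemma}\label{k3}
a) For $N(\delta)=4,5,9,11$ we have $K_1=28,25,18,17$.\\
b) For $N(\delta)=19,31,49$ we have $K_1\leq60/\sqrt{N(\delta)}$.\\
c) For $\delta=6(2+\eps)$ we have $4.6<K_1<4.8$.
\end{lemma}
\begin{proof}
Let $\chi$ be the character of $F(\sqrt\delta)/F$. Counting solutions modulo $v$ we get $\alpha_v=1+\chi(v)q^{-2}$ for $v\nmid2\delta$, and $\alpha_v=1+q^{-2}$ for $v\mid\delta$. None of the odd $\delta$ in the lemma is a square modulo 4, so for them (\ref{dens}) gives $\alpha_2=1-4^{-4}$. Since $|L^\vee/L|=4N(\delta)$, $\zeta_F(-1)=\frac1{30}$ and $\zeta_F(-3)=\frac1{60}$, formula (\ref{siegel}) becomes
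$$K_1=\frac{64}{\sqrt{N(\delta)}}\prod_v\frac{\alpha_v}{1+q^{-2}}=\frac{900\,\zeta_{F(\sqrt\delta)}(-1)}{\prod_{v\mid\delta}(q^2-1)}.$$
In a) the quartic fields have discriminants $1600,2000,3600,4400$, and the zeta values are $\frac7{15},\frac23,\frac85,\frac{34}{15}$. In b) all factors of the first product are at most 1, and the factor at 2 is $\frac{15}{16}$. In c) we have $64/\sqrt{180}=4.770\ldots$, and $\chi(v)=1$ at both primes of norm 11. So the product is at least $\prod_{q\geq19}(1-q^{-2})^2$, which exceeds $0.969$ because $\zeta_F(2)=1.16167\ldots$
\end{proof}

\subsection*{Reflections, $n=4$}

Let $\chi$ be the character of $E/F$, and let $N=\prod N_v$ be the norm of its conductor. If $\delta$ is odd and $-\delta$ is a square modulo 4, then $N=N(\delta)\equiv1\pmod4$. Otherwise $N=16N(\delta)$. We have $|L^\vee/L|=N$ and
\begin{equation}\label{fe}
L(-2,\chi)=\frac{16\,(5N)^{5/2}}{(2\pi)^6}L(3,\chi).
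\end{equation}
Up to conjugation of $\delta$, the fields with $N\leq64$ are the following. Each has one bad prime.
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|}
\hline
$\delta$ & $2+\eps$ & $3$ & $1$ & $6+\eps$ & $7$ & $7+3\eps$ & $2$\\
\hline
$N$ & 5 & 9 & 16 & 41 & 49 & 61 & 64\\
$L(-2,\chi)$ & $4/5$ & $32/9$ & 15 & 160 & $1728/7$ & 420 & 474\\
\hline
\end{tabular}
\end{center}

\begin{lemma}\label{k4}
a) For every $L_{4,\delta}$
$$K_a\leq\frac{2N^2}{L(-2,\chi)}\prod_{v\mid a}2q^{-2}\prod_{v\ \mathrm{bad},\ v\nmid a}(1+N_v^{-2}).$$
b) For $N(\delta)=1,5,9,41$ we have $K_1=34,60,45,21$. For $\delta=1$ we also have $K_2=2$.
\end{lemma}
\begin{proof}
If $v$ is not bad, then $\alpha_v=1-\chi(v)q^{-3}$. So (\ref{siegel}) and (\ref{fe}) give
$$K_a=\frac{2N^2}{L(-2,\chi)\,N(a)^2}\prod_{v\ \mathrm{bad}}\alpha_v.$$
Let $v$ be bad, $N_v=q^f$, and let $t$ be a unit. The set of integers $y$ of $E_v$ with $\Nm(y)\equiv t\pmod{v^j}$ has volume $q^{-j}$ for $j<f$. For $j\geq f$ its volume is $2q^{-j}$ if $t$ is a norm, and $0$ otherwise. If $v\nmid a$, then (\ref{dens}) gives $\alpha_v=1\pm N_v^{-2}$, with the sign plus when $au_v$ is a norm. If $v\mid a$, we multiply $y$ by a uniformizer of $E_v$ and get $\alpha_v\leq2$. This proves a).

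In b) there is one bad prime, and $u_v$ is a non-norm at it. So $K_1=2(N^2-1)/L(-2,\chi)$. For $\delta=1$, $a=2$ only the term $j=0$ of (\ref{dens}) is nonzero, so $\alpha_2=\frac{15}{16}$ and $K_2=2$.
\end{proof}

\section*{Elements of finite order}

Let $\Gamma=\Gamma_{n,\delta}$, where either $n=3$ and $\delta$ is prime, or $n=4$ and $N(\delta)\in\{1,5,9,41\}$. An element with an eigenvector in $\D^\bullet$ has finite order, so to bound $a(m)$ we study such elements.

We will use the following consequences of Hilbert reciprocity. An admissible space of dimension 3 or 5 is nonsplit at an odd number of primes. An admissible space of dimension 4 and determinant 1 is anisotropic at an odd number of primes. A totally definite ternary space is anisotropic at an even number of primes. We also notice that a plane with a rotation of order $3$, $4$ or $5$ has determinant $3$, $1$ or $2+\eps$ respectively. A plane of determinant 3 is hyperbolic at $v=2$.

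\begin{lemma}\label{mult}
Let $m\in\{3,4,5\}$, and let $v$ be the prime dividing $m$. If $a(m)\geq2$, then $v\mid\delta$ for $n=3$, and $v$ does not split in $E$ for $n=4$. If $a(m)\geq3$, then $n=4$, $a(m)=3$, and $(m,\delta)$ is $(3,3)$ or $(5,2+\eps)$.
\end{lemma}
\begin{proof}
Let $\gamma z=\zeta_mz$, $z\in\D^\bullet$, and let $\zeta_m$ be a multiple eigenvalue of $\gamma$. Passing to a power of $\gamma$, we may assume that its order is a prime power. The sum $W$ of the eigenspaces of $\zeta_m^{\pm1}$ is an admissible subspace of $V$.

If $\dim W=6$, then $\delta=3$, $1$ or $2+\eps$ for $m=3,4,5$, and $v$ ramifies in $E$. The case $m=4$ is impossible, because there $\theta(\gamma)=2^3$.

If $\dim W=4$, then $\det W=1$, so $W$ is anisotropic at some prime $w$. By Hensel's lemma the reduction of $W\cap L_w$ has a kernel of dimension at least 2. So $W\cap L_w$ is not an orthogonal summand of $L_w$. Hence $w$ divides the order of $\gamma$, i.e. $w=v$. Since $V_v\supset W_v$, the Witt index of $V_v$ is at most $n-2$, which is the required statement.
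\end{proof}

\begin{lemma}\label{minus}
Let $\delta$ be an odd prime. Let $\gamma\in\Gamma$ have order a power of 2, and assume that its $(-1)$-eigenspace $W$ is admissible. Then:\\
a) Either $\dim W=2$ and $\det W\in\{1,2\}$, or $W$ is anisotropic at 2.\\
b) $\dim W\leq3$, except when $n=4$, $\delta=2+\eps$. If $n=3$, $\delta=3$, then $\dim W=2$.\\
In particular, $L$ has no long roots.
\end{lemma}
\begin{proof}
By the formula of Zassenhaus \cite{zas}, $\theta(\gamma)=\det W\cdot\det\bigl(\frac{1+\gamma}2|_{W^\perp}\bigr)$. So $\det W\in\{1,2\}$, and $\det W=1$ if $\gamma$ is an involution. The non-real eigenvalues contribute a square to $\det V$, so $\gamma$ has a nonzero fixed vector. For odd $v$ the lattice $W\cap L_v$ is an orthogonal summand of $L_v$ and its determinant has even valuation, so it is unimodular.

a) If $\dim W=3$, then $W$ is split at the odd primes, so it is anisotropic at 2. If $\dim W=4$, then $\gamma$ is an involution, $\det W=1$, and we get the same conclusion. If $\dim W=5$, then $n=4$ and $\gamma=-r_e$ for a root $e$. As $L_2$ is unimodular, $Q(e)$ is a unit at 2, and it is represented by the norm form. By Witt's theorem $W_2\supset U^2$. So $W$ is split at all primes, which is impossible.

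b) Outside the excluded case $V_2$ has Witt index $n-1$, because 2 splits in $E$ for $N(\delta)=9,41$. So its anisotropic subspaces have dimension at most 3. Let $n=3$, $\delta=3$, $\dim W=3$. Then $\gamma$ is an involution and $\det W^\perp=3$. So $W^\perp$ is hyperbolic at 2 and $W$ is isotropic at 2, contrary to a).

If $e$ were a long root, then $\theta(-r_e)=1$, and $\gamma=-r_e$ would have $\dim W=n+1$.
\end{proof}

\begin{lemma}\label{six}
a) $a(6)=0$, except when $n=4$, $\delta=1$.\\
b) $a(10)=0$ for $n=3$, $N(\delta)=9,11$, and for $n=4$, $N(\delta)=41$.
\end{lemma}
\begin{proof}
Assume that an element of $\Gamma$ multiplies $z\in\D^\bullet$ by $\zeta_{2p}$, where $p=3$ or $5$. Let $\gamma$ be its 2-part, $g$ its $p$-part, and $W$ the $(-1)$-eigenspace of $\gamma$. Then $W$ contains a $g$-invariant plane $H$ on which $g$ has order $p$.

a) Here $\det H=3$ and $H$ is hyperbolic at 2. For an odd prime $\delta$ this contradicts lemma \ref{minus}.a). Let $n=3$, $\delta=2$. By lemma \ref{mult} the plane $H$ is spanned by $z,\bar z$ and is the whole sum of the $\zeta_3^{\pm1}$-eigenspaces of $g$. So $H^\perp$ is a totally definite ternary space of determinant 6, isotropic at the primes $v\nmid6$. It is anisotropic at 2, and hence also at 3. The transformations $\pm\gamma|_{H^\perp}$ have spinor norms 3 and 2, so one of them is a rotation of order 2 or 4. Its plane of rotation has determinant $1$, $2$ or $3$. Such a plane is isotropic at 3 or at 2, which is a contradiction.

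b) Here $\det H=2+\eps$. By lemma \ref{minus}, $\dim W=3$ and $W$ is anisotropic at 2. In particular $N(\delta)\neq9$.

We claim that $\gamma$ is an involution. For $n=3$ this is clear, since it has a fixed vector. For $n=4$ the space $V_2$ is hyperbolic, so the totally definite ternary space $W^\perp$ is anisotropic at 2. Then it is anisotropic at $\delta$ as well. As $-1$ is a square modulo 41, it contains no plane of determinant 1, and the claim follows.

Thus $\det W=1$ and $W\cong H\oplus\langle2+\eps\rangle$. By lemma \ref{mult} we have $a(5)\leq1$, because $\sqrt5$ splits in $E$ for $N(\delta)=41$. So $H\cap L_2$ is an orthogonal summand of $L_2$. It is a multiple of the unramified norm form, and it is unimodular because the kernel of $L/2L$ is zero. Therefore it represents all units, and $W$ is isotropic at 2. This is a contradiction.
\end{proof}

\subsection*{The proof of theorem \ref{exist}}
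\begin{proof}
By lemmas \ref{k3}.a) and \ref{k4}.b), $K(\Gamma_{n,\delta})=K_1=n+\sum k_i$ in all cases.

If $a(m)>0$, then $[F(\zeta_m):F]\leq n+2$. Besides $m=2,3,4,5,6,10$ this leaves two groups of values, and for them $a(m)\leq1$. If $m\in\{8,12,15,20,30\}$, then $a(m')\geq2$ for each $m'\in\{3,4,5\}$ dividing $m$. If $m\in\{7,9,14,18\}$, then $n=4$, and $\delta=7$ for $m=7,14$, while $\delta=3$ for $m=9,18$. Also $a(m)\leq a(m')$ whenever $m'\mid m$.

For $n=4$ the primes among $2,3,\sqrt5$ which split in $E$ are $3,\sqrt5$ for $\delta=1$, none for $\delta=2+\eps$, the prime $2$ for $\delta=3$, and $2,\sqrt5$ for $N(\delta)=41$. A $(-1)$-eigenspace $W$ contributes at most $\dim W-1$ to $a(2)$, and at most $\frac12\dim W$ to $a(10)$. Finally, $-1\notin\Gamma_{3,2}$. So lemmas \ref{mult}--\ref{six} give the following upper bounds.
\begin{center}
\begin{tabular}{|c|c|cccccc|c|}
\hline
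$n$ & $N(\delta)$ & $a(2)$ & $a(3)$ & $a(4)$ & $a(5)$ & $a(6)$ & $a(10)$ & other possible $m$\\
\hline
3 & 4 & 3&1&2&1&0&1& 8\\
3 & 5 & 2&1&1&2&0&1& none\\
3 & 9 & 1&2&1&1&0&0& none\\
3 & 11 & 2&1&1&1&0&0& none\\
\hline
4 & 1 & 5&1&2&1&1&1& 8\\
4 & 5 & 3&2&2&3&0&2& 8, 15, 20\\
4 & 9 & 2&3&1&2&0&1& 9, 15\\
4 & 41 & 2&2&1&1&0&0& none\\
\hline
\end{tabular}
\end{center}
Each bound equals the number of weights divisible by $m$. By lemma \ref{crit} the algebras $A(\Gamma_{n,\delta})$ are free.

For $L=L_{3,2}$ and $L=L_{4,1}$ the group $\Gamma_{n,\delta}$ has index 2 in $O^+(L)$. The quotient acts on $A(\Gamma_{n,\delta})$ as an involution, and we choose its eigenvectors as generators. The divisorial part of its fixed locus is the image of the long mirrors. For $L_{3,2}$ the involution is induced by $-1$, so it changes the sign of the generator of weight 3 only. This also shows that $K_2=3$ for $L_{3,2}$. For $L_{4,1}$ there are long mirrors, so again exactly one generator changes sign, and its weight is $K_2=2$. In both cases we get the generators of $A(O^+(L))$ by squaring this generator.
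\end{proof}

\section*{Estimation of volumes, the ground field}

From now on $n\geq3$ and $A(\Gamma)$ is free. We put $P=k_0\cdots k_n$.

The group $\Gamma$ is Zariski dense and generated by reflections, so it preserves a quadratic space $V$ over its adjoint trace field $F$ \cite{vin71}. By Margulis' theorem $\Gamma$ is arithmetic. Hence $F$ is totally real and $V$ may be taken admissible. Since $\Gamma$ is cocompact, $F\neq\Q$. Let $d$, $D$, $h$ and $h^+$ be the degree, the discriminant, the class number and the narrow class number of $F$.

For each prime $v$ the group $\Gamma$ fixes a point of the Bruhat--Tits building. So it normalizes a coherent family of parahoric subgroups $\Lambda_v\subset\mathrm{Spin}(V_v)$. Let $\Lambda=\mathrm{Spin}(V)\cap\prod\Lambda_v$, let $\bar\Lambda$ be its image in $SO(V)$, and put
$$I=[\bar\Lambda:\Gamma\cap\bar\Lambda],\qquad T=[\Gamma:\Gamma\cap\bar\Lambda].$$
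Parahoric subgroups of the spinor group are their own normalizers. So $\Gamma\cap\bar\Lambda$ is the kernel of $(\det,\theta)$ on $\Gamma$, and $T$ is a power of 2. Let $s$ be the number of primes at which $\Lambda_v$ is not hyperspecial. The values of $\theta$ on $\Gamma\cap SO(V)$ are totally positive and have even valuation at all other primes. Hence $T\leq2^{s+1}h^+$.

Let $r=[n/2]+1$. For odd $n$ put $\mathcal Z=\zeta_F(-1)\zeta_F(-3)\cdots\zeta_F(-n)$. For even $n$ put $\mathcal Z=\zeta_F(-1)\zeta_F(-3)\cdots\zeta_F(1-n)L(-\frac n2,\chi)$, where $\chi$ is the discriminant character of $V$. Prasad's formula \cite{pra,gro} and Hirzebruch's proportionality give
$$\Vol(\bar\Lambda)=2^{2-rd}\,|\mathcal Z|\,\lambda,\qquad\lambda=\prod\lambda_v .$$
The positive integer $\lambda_v$ is the ratio of the prime-to-$q$ parts of the orders of two finite groups. The first is the reductive quotient of a special parahoric subgroup of the quasi-split inner form (a hyperspecial one, if it exists). The second is the reductive quotient of $\Lambda_v$. So the first equality in (\ref{basic}) means that
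\begin{equation}\label{vol}
I\cdot P\cdot\lambda\cdot|\mathcal Z|=2^{rd-2}\,T.
\end{equation}
In particular, the numerator of $\lambda\mathcal Z$ has no odd prime factors.

\begin{lemma}\label{field}
$F=\Q(\sqrt5)$ and $n\leq4$.
\end{lemma}
\begin{proof}
Write the arguments of the $r$ factors of $\mathcal Z$ as $1-j$. Let $\mathcal E>1$ be the product of the same functions at the points $j$. Put $C_n=\prod\frac{(2\pi)^j}{(j-1)!}$ and $g=\frac{(n+1)(n+2)}2$. For example, $C_3=10254.8\ldots$ and $C_4=1.2718\ldots\cdot10^6$. We apply the functional equations to (\ref{vol}). Each of the $s$ primes contributes a factor of at least 2, either to $\lambda$ or through the conductor of $\chi$. So
\begin{equation}\label{disc}
D^{g/2}\,\mathcal E\leq\tfrac12\,C_n^{\,d}\,h^+ .
\end{equation}
Put $\sigma=3$ if $n=4$, and $\sigma=2$ otherwise. Comparing Euler factors we get $\mathcal E\geq\zeta_F(\sigma)$. By Minkowski's bound $h\leq(d!\,d^{-d}\sqrt D)^\sigma\zeta_F(\sigma)$, and $h^+\leq2^{d-1}h$. Therefore
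$$D^{(g-\sigma)/2}\leq2^{d-2}\,(d!\,d^{-d})^\sigma\,C_n^{\,d}.$$
For $d\geq6$ this gives $D^{1/d}<8$, and there are no such totally real fields \cite{voi}. For $d=2,3,4,5$ it gives $D\leq76,\ 600,\ 4530,\ 35000$. All totally real fields in this range have $h^+\leq2$, except for $D=60$, where $h^+=4$ and (\ref{disc}) fails. So $D^{1/d}\leq C_n^{2/g}$. This number is less than $6.52$ for $n\leq6$, less than $3.43$ for $n=7,8$, less than $2.8$ for $9\leq n\leq12$, and less than $2$ for $n\geq13$. Inequality (\ref{disc}) also fails for $D=41$, where $h^+=1$. Besides $\Q(\sqrt5)$ the following fields remain.
\begin{center}
\begin{tabular}{|c|c|c||c|c|c||c|c|c|}
\hline
$d$&$D$&$\zeta_F(-3)$&$d$&$D$&$\zeta_F(-3)$&$d$&$D$&$\zeta_F(-3)$\\
\hline
2&8&$11/120$&2&29&$157/20$&3&169&$103\cdot109/390$\\
2&12&$23/60$&2&33&$3\cdot47/10$&3&229&$31\cdot43/15$\\
2&13&$29/60$&2&37&$1129/60$&3&257&$31\cdot61/15$\\
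2&17&$41/30$&2&40&$19\cdot83/60$&4&725&$541/15$\\
2&21&$7\cdot11/30$&3&49&$79/210$&4&1125&$2\cdot13\cdot97/15$\\
2&24&$3\cdot29/20$&3&81&$199/90$&4&1600&$11\cdot19\cdot83/30$\\
2&28&$113/15$&3&148&$577/30$&&&\\
\hline
\end{tabular}
\end{center}
By \cite{dr}, the factor of $\mathcal Z$ with argument $1-j$ is integral at every odd prime $\ell$ such that $\ell\nmid D$ and $(\ell-1)\nmid2j$. If $n\leq6$, then $j\in\{2,3,4,6\}$. So for each field in the table the largest prime in the numerator of $\zeta_F(-3)$ remains in the numerator of $\mathcal Z$, which contradicts (\ref{vol}).

The cases left to exclude are $D=8$, $n=7,8$ and $D=5$, $5\leq n\leq12$. Here $\zeta_F(-5)=19^2/252$ and $67/630$ respectively, and the same argument applies with $\ell=19$ and $\ell=67$.
\end{proof}

Now (\ref{vol}) takes the form
\begin{equation}\label{ip}
IP\lambda=7200\,T\quad(n=3),\qquad IP\lambda\,L(-2,\chi)=28800\,T\quad(n=4).
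\end{equation}
We notice that for every prime of $F$ each of the numbers $q^2+1$ and $q^2\pm q+1$ is not a divisor of $2^e\cdot225$ for any $e$. Indeed, $q^2+1$ is not divisible by 3 or 4, and it divides 50 only for $q=2,3,7$. The numbers $q^2\pm q+1>3$ are not divisible by 2, 5 or 9. In fact each of these numbers has a prime factor greater than 5. For $q^2\pm q+1$ we have just seen it. For $q^2+1$ it is the classical fact that $x^2+1=5^e$ and $x^2+1=2\cdot5^e$ have no solutions with $x>7$ (Lebesgue, St{\o}rmer).

\begin{lemma}\label{latt}
After rescaling $Q$, the group $\Gamma$ is contained in $O^+(L)$ for a lattice $L=L_{n,\delta}$, and $\Lambda_v$ is the stabilizer of $L_v$. We have $\lambda=\prod_{v\mid\delta}(q^2-1)$ for $n=3$, and $\lambda=1$ for $n=4$. The number $IP$ has no prime factors greater than 5.
\end{lemma}
\begin{proof}
Let $n=4$. By \cite{dr} a prime $\ell>5$ can divide the denominator of $L(-2,\chi)$ only if $\ell=7$ and $E=F(\sqrt{-7})$. In this case $L(-2,\chi)=1728/7$, which contradicts (\ref{ip}) because $27\nmid28800\,T$. So for both values of $n$ the number $IP\lambda$ has no prime factors greater than 5.

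For $n=3$ the factor $\lambda_v$ is divisible by $q^2+1$, with two exceptions. Either $\Lambda_v$ is hyperspecial and $\lambda_v=1$, or $V_v$ is nonsplit, the reductive quotient is $SL_2(q^2)$, and $\lambda_v=q^2-1$. Let $\delta$ be the product of the primes of the second kind, and rescale $Q$ so that $\det V=\delta$. Then each $\Lambda_v$ is the stabilizer of a maximal lattice.

For $n=4$ the factor $\lambda_v$ is divisible by $q^2+1$ or by $q^2\pm q+1$, unless the group is quasi-split at $v$ and $\Lambda_v$ is special with $\lambda_v=1$. These special subgroups are conjugate under similitudes. So $\Lambda_v$ is the stabilizer of a lattice with the form $c_v(U^2\oplus\Nm)$. As $h^+=1$, we can rescale $Q$ by a totally positive number so that all $c_v$ become units.

In both cases $L_v$ is the only maximal lattice invariant under $\Lambda_v$, so $\Gamma$ preserves it.
\end{proof}

\section*{Subgroups of finite index}

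The group $\mathrm{Spin}(V)$ has type $B_2$ for $n=3$. For $n=4$ it is the special unitary group of a Hermitian form in four variables over $E$. It has real rank 2. For such groups the congruence kernel is central, and the group of rational points has no proper noncentral normal subgroups \cite[Chapter 9]{pr}. The metaplectic kernel is trivial, because $\mathrm{Spin}(n,2)$ is not simply connected \cite{meta}. So the profinite completion of $\Lambda$ is $\hat\Lambda=\prod\Lambda_v$. The group $\Gamma\cap\bar\Lambda$ defines an open subgroup $\Delta\subset\hat\Lambda$ of index $I$.

Let $S_v=\Omega(\bar L_v)/\text{centre}$. This is one of the simple groups $PSL_2(q^2)$, $\Omega_5(q)$, $PSL_4(q)$, $PSU_4(q)$. The kernel $R_v$ of $\Lambda_v\to S_v$ is an extension of the centre of the reductive quotient by a pro-$p$ group, where $p\mid q$.

\begin{lemma}\label{sub}
Let $\Delta'$ be a maximal subgroup of $\hat\Lambda$ containing $\Delta$. Then there is a prime $v$ with $q\in\{4,5,9\}$ such that one of the following statements is true:\\
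a) $\Delta'\not\supset R_v$ and $q^4\mid I$.\\
b) $\Delta'$ is the preimage of a subgroup of index $q^2(q^2-1)/2$ in $S_v$. This subgroup is dihedral in $S_v=PSL_2(q^2)$, or it is $PSL_2(q^2).2$ in $S_v=\Omega_5(q)$.\\
In particular, $I=1$ or $I\geq120$.
\end{lemma}
\begin{proof}
First we check that $\Lambda_v$ is perfect. It is generated by its intersections with the root subgroups and with the centralizer of a maximal split torus. These are generated by elements of subgroups $SL_2(\OO')\subset\Lambda_v$, where $\OO'$ is the ring of integers of $F_v$ or of a quadratic extension. The subgroups come from the sublattices $U\oplus\langle u\rangle$, $U^2$ and $U\oplus u\Nm$ with a unit $u$. (For $n=3$, $v\mid\delta$ the centralizer gives the unit group of a maximal quaternion order, which is generated by the units of its unramified quadratic subrings.) As $q\geq4$, the groups $SL_2(\OO')$ are perfect.

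Assume $\Delta'\not\supset R_v$. Then the primitive action on $\hat\Lambda/\Delta'$ is affine, and its group of translations $W$ lies in the image of $R_v$. Since $\hat\Lambda$ is perfect, $W$ is a nontrivial irreducible module in characteristic $p$ for the reductive quotient of $\Lambda_v$. By lemma \ref{latt} we have $p\leq5$, so $q=4,5,9$. An element of order $17$, $13$ or $41$ respectively acts nontrivially on $W$. Hence $q^4$ divides $|W|$, and we get a).

Otherwise $\Delta'$ comes from a maximal subgroup of $\prod S_v$. A diagonal subgroup has index $|S_v|$, which has a prime factor greater than 5. So $\Delta'$ comes from a maximal subgroup of one $S_v$, and its index has no prime factors greater than 5. Parabolic subgroups don't have this property, so $p\leq5$. For $q=4,5,9$ the tables of maximal subgroups \cite{bhr} leave exactly the subgroups in b).
\end{proof}

\begin{lemma}\label{index}
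If $L$ is one of the lattices from theorem \ref{exist}, then $I=1$.
\end{lemma}
\begin{proof}
There is one bad prime, so $T\leq4$. By (\ref{ip}), $IP$ divides $1920$, $1200$, $360$, $240$ for $n=3$, $N(\delta)=4,5,9,11$. It divides $7680$, $144000$, $32400$, $720$ for $n=4$, $N(\delta)=1,5,9,41$. The long mirrors have weight at most 3 and $K(\Gamma)\geq7$, so $\Gamma$ contains a short reflection.

Assume that case b) of lemma \ref{sub} occurs. Let $\ell=17,13,41$ for $q=4,5,9$. The image $H_0$ of $\Delta$ in $O(\bar L_v)$ has order divisible by $\ell$. It is normal in the image $H$ of $\Gamma$, and $H/H_0$ is abelian.

Assume $S_v=PSL_2(q^2)$. Then $H$ has a normal subgroup $\langle g\rangle$ of order $\ell$, which acts irreducibly on the four-dimensional space $\bar L_v$. For a short reflection $r_e\in\Gamma$ the commutator $[r_e,g]\in\langle g\rangle$ fixes a plane, so it is trivial. Then $g$ preserves the line spanned by $e$, which is impossible.

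Assume $S_v=\Omega_5(4)=Sp_4(4)$. Then $K_1\in\{25,18,17,34\}$. The proofs of lemmas \ref{k3} and \ref{k4} show that $L_2=U^2\oplus M$, where $M$ does not represent 1 modulo 4. So every short reflection reduces to one of the 255 transvections, and $\Lambda$ permutes them transitively. The proper subgroup $H$ lies in $Sp_2(16).2$ or in $O_4^-(4)$. The first group contains no transvections, and the second contains 68. The mirrors over these 68 transvections form a $\Gamma$-invariant divisor of weight $\frac4{15}K_1\notin\frac12\mathbb Z$. This contradicts theorem \ref{nec}.

Assume $S_v=\Omega_5(q)$, $q=5,9$. Then $I$ is divisible by $300$ or $3240$. For $n=3$ this leaves only $q=N(\delta)=5$, where $S_v=PSL_2(25)$. So $n=4$ and $v$ is bad. The group $H_0$ preserves exactly one line, and the orthogonal complement of this line is nonsplit. So $H$ preserves the line too. The short roots are equally distributed among the $q^2(q^2-1)/2$ lines of this type, because their density is $1-q^{-2}$. We get a $\Gamma$-invariant divisor of weight $60/300$ or $45/3240$, which again contradicts theorem \ref{nec}.

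So only case a) can occur. From the values of $IP$ we see that then $n=4$, $\delta=1$, $q=4$. No maximal subgroup contains both $\Delta$ and the pro-2 group $R_2$. Hence $\Delta R_2=\hat\Lambda$ and $I$ is a power of 2. As $IP=1920\,T$, the number $P$ is divisible by 15, and $K(\Gamma)\geq4+1+1+1+3+5=15$.

On the other hand, let $\Gamma'$ be a maximal subgroup of $\Gamma\bar\Lambda$ containing $\Gamma$. The action on its cosets is affine, and the group of translations $W$ is the image of $R_2$. As in lemma \ref{sub}, $Sp_4(4)$ acts on $W$ nontrivially. Since $|W|\leq2^9$, Clifford's theorem shows that $W$ is an irreducible four-dimensional module over $\mathbb F_4$. A short reflection induces a nontrivial inner automorphism of $Sp_4(4)$, so its linear part is $\mathbb F_4$-linear and nontrivial. Hence it fixes at most a quarter of the cosets. The contribution of a conjugacy class of reflections to $K(\Gamma')$ is the weight of its mirrors times the proportion of fixed cosets (cf. \cite{lw}). So $K(\Gamma)\leq K(\Gamma')\leq\frac{34}4+2<15$, which is a contradiction.
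\end{proof}

\section*{Estimation of volumes, $n=3$}

\begin{lemma}\label{n3}
If $n=3$, then $\delta$ is a prime of norm $4$, $5$, $9$ or $11$.
\end{lemma}
\begin{proof}
The number $s$ of prime factors of $\delta$ is odd, and $\prod_{v\mid\delta}(q^2-1)$ divides $7200\cdot2^{s+1}$ by (\ref{ip}). The smallest values of $q^2-1$ are $15,24,80,120,120,360$.

Assume $s\geq3$. Then the only possibility is $\delta=6(2+\eps)$. By lemma \ref{k3}.c) the union of all short mirrors of $L$ is an invariant divisor whose weight is not in $\frac12\mathbb Z$. This is impossible.

Assume $s=1$. Then $q^2-1$ divides $28800$, so $q\in\{4,5,9,11,19,31,49\}$. Let $q=19,31,49$. By lemma \ref{minus} there are no long roots, so $T=2$ and $IP=40,15,6$. By lemma \ref{sub} we have $I=1$. Four positive integers with product $40,15,6$ have sum at least $11,10,7$. So $K(\Gamma)\geq14,13,10$, which contradicts lemma \ref{k3}.b).
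\end{proof}

\section*{Estimation of volumes, $n=4$}

\begin{lemma}\label{n4}
If $n=4$, then $N\in\{5,9,16,41\}$.
\end{lemma}
\begin{proof}
The values $L(-2,\chi)=1728/7$, $420$, $474$ contradict (\ref{ip}). So we need to exclude $N>64$. Put
$$b=\prod_{v\ \mathrm{bad}}(1+N_v^{-2}),\qquad B=\prod_{v\ \mathrm{bad}}(1+N_v^{-2}+2q^{-2}),\qquad x=\frac1{L(3,\chi)}.$$
Then $x^{\pm1}\leq\zeta_F(3)<1.0276$. By lemma \ref{k4}.a) and (\ref{fe})
\begin{equation}\label{upper}
9\leq K(\Gamma)\leq137.59\,xB/\sqrt N .
\end{equation}
If all roots of $\Gamma$ have the same norm, then $B$ can be replaced by $b$.

Assume there are at least three bad primes. If 2 is among them, then $N\geq720$ and $B<\zeta_F(2)^3<1.57$. Otherwise $N\geq495$ and $B<(\frac{15}{16}\zeta_F(2))^3<1.3$. Both cases contradict (\ref{upper}).

From the description of the conductor we get three remaining cases:\\
1) There is one bad prime, $N\geq89$, and $b,B<1.001$.\\
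2) There are two bad primes, one of them has norm at least 11, $N\geq121$, $b<1.049$ and $B<1.158$.\\
3) $\delta=2(2+\eps)$ or $\delta=6$, $N\geq320$, $b<1.049$ and $B<1.27$.

In each of them (\ref{fe}), (\ref{ip}) and $T\leq2^{s+1}$ give $IP<120$. So $I=1$ by lemma \ref{sub}, and
$$K(\Gamma)-4=\sum k_i\geq5P^{1/5}\geq104.36\,(xT/2)^{1/5}/\sqrt N.$$
If the roots of $\Gamma$ have at least two different norms, then $T\geq4$. Comparing with (\ref{upper}) we get
$$4\sqrt N\leq\max(141.4\,b-104.9,\ \ 141.4\,B-120.5).$$
In the three cases the right hand side is less than $37$, $44$, $60$, and the left hand side is at least $37$, $44$, $71$. This is a contradiction.
\end{proof}

\subsection*{The proof of theorem \ref{main}}
\begin{proof}
By lemmas \ref{field}, \ref{latt}, \ref{n3} and \ref{n4} we may assume that $\Gamma\subset O^+(L)$, where $L=L_{n,\delta}$ is one of the lattices from theorem \ref{exist}. By lemma \ref{index} and its proof, $\Gamma$ contains $\bar\Lambda$ and a short reflection. So it contains $\Gamma_{n,\delta}$, which has index 2 in $O^+(L)$. Since $\Gamma$ is generated by reflections, it can be equal to $O^+(L)$ only if $L$ has long roots. By lemma \ref{minus} this leaves $L_{3,2}$ and $L_{4,1}$.

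Groups with different weights are not conjugate. Two groups of the table with the same weights are not conjugate either. Indeed, the conjugacy class of $\Gamma$ determines the embedded field $F\subset\mathbb R$ and the algebraic group over $F$, and hence the bad prime.
\end{proof}

\section*{Conclusion}

We compare the classification with what is known for groups defined over $\Q$. There a free algebra is possible only for $n\leq10$ \cite{vs}. Wang found the 26 groups with a free algebra which contain the discriminant kernel of a lattice $U^2\oplus L_0$ \cite{wang}. Li and Wang proved that there are finitely many such groups over $\Q$ altogether \cite{lw}. These results do not apply to cocompact groups, and we know of no published cocompact example with $n\geq3$.

Formula (\ref{ip}) was not used in the proof of theorem \ref{exist}, so it gives an independent check of the weights. For the groups $\Gamma_{3,\delta}$ it predicts $P=960,600,180,120$, and for $\Gamma_{4,\delta}$ it predicts $P=3840,72000,16200,360$. These are the products of the weights in the table.

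Assume $n=2$, which is the case of \cite{stu}. We have not classified the cocompact groups here, but lemma \ref{crit} gives a compact analogue of the free algebra of symmetric Hilbert modular forms for $\Q(\sqrt5)$. Let $\delta=5+\eps$, so that $E=F(\sqrt\delta)$ is the totally real quartic field of discriminant 725. Let $L$ be the admissible lattice with $L_v=U\oplus u_v\Nm$, where $u_v$ is a non-norm exactly at the prime $\delta$ of norm 29. Let $\Gamma$ be the kernel of $\theta$ in $O(L)$. Formula (\ref{siegel}) gives $K(\Gamma)=2\cdot28/L(-1,\chi)=14$, because $\zeta_E(-1)=\frac2{15}$.

As $\det V$ is not a square, $a(m)\leq1$ for $m=3,4,5$, and $a(m)=0$ when $[F(\zeta_m):F]>2$. In the proof of lemma \ref{minus} the case $\dim W=3$ is now excluded in the same way as the case $\dim W=5$ was. So $W$ is a plane of determinant 1 or 2, which gives $a(2)\leq1$ and $a(6)=a(10)=0$. Therefore the algebra of symmetric automorphic forms on this compact quaternionic Shimura surface is free, with generators of weights $3,4,5$.

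\begin{thebibliography}{99}
\bibitem{ai} H. Aoki, T. Ibukiyama, Simple graded rings of Siegel modular forms, differential operators and Borcherds products, Internat. J. Math. 16 (2005).
\bibitem{abs} L. Avramov, R.-O. Buchweitz, J. Sally, Laurent coefficients and Ext of finite graded modules, Math. Ann. 307 (1997).
\bibitem{bhr} J. Bray, D. Holt, C. Roney-Dougal, The maximal subgroups of the low-dimensional finite classical groups, Cambridge University Press, 2013.
\bibitem{bru} J. H. Bruinier, Regularized theta lifts for orthogonal groups over totally real fields, J. Reine Angew. Math. 672 (2012).
\bibitem{dr} P. Deligne, K. Ribet, Values of abelian $L$-functions at negative integers over totally real fields, Invent. Math. 59 (1980).
\bibitem{gro} B. Gross, On the motive of a reductive group, Invent. Math. 130 (1997).
\bibitem{ko} S. Kobayashi, T. Ochiai, Characterizations of complex projective spaces and hyperquadrics, J. Math. Kyoto Univ. 13 (1973).
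\bibitem{kud} S. Kudla, Algebraic cycles on Shimura varieties of orthogonal type, Duke Math. J. 86 (1997).
\bibitem{lw} J. Li, H. Wang, Finiteness of strongly reflective modular forms, arXiv:2611.16819.
\bibitem{pr} V. Platonov, A. Rapinchuk, Algebraic groups and number theory, Academic Press, 1994.
\bibitem{pra} G. Prasad, Volumes of $S$-arithmetic quotients of semi-simple groups, Publ. Math. IH\'ES 69 (1989).
\bibitem{meta} G. Prasad, A. Rapinchuk, Computation of the metaplectic kernel, Publ. Math. IH\'ES 84 (1996).
\bibitem{py} G. Prasad, S.-K. Yeung, Fake projective planes, Invent. Math. 168 (2007).
\bibitem{spr} T. A. Springer, Regular elements of finite reflection groups, Invent. Math. 25 (1974).
\bibitem{stu} E. Stuken, Nonfreeness of algebras of symmetric Hilbert modular forms of even weight for $\Q(\sqrt d)$ where $d>5$, arXiv preprint, 2017.
\bibitem{vin71} E. B. Vinberg, Rings of definition of dense subgroups of semisimple linear groups, Math. USSR Izv. 5 (1971).
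\bibitem{vin} E. B. Vinberg, Some free algebras of automorphic forms on symmetric domains of type IV, Transform. Groups 15 (2010).
\bibitem{vs} E. B. Vinberg, O. V. Shvartsman, A criterion of smoothness at infinity for an arithmetic quotient of the future tube, Funct. Anal. Appl. 51 (2017).
\bibitem{voi} J. Voight, Enumeration of totally real number fields of bounded root discriminant, ANTS VIII, Lecture Notes in Comput. Sci. 5011 (2008).
\bibitem{wang} H. Wang, The classification of free algebras of orthogonal modular forms, Compos. Math. 157 (2021).
\bibitem{wat} K. Watanabe, Some remarks concerning Demazure's construction of normal graded rings, Nagoya Math. J. 83 (1981).
\bibitem{zas} H. Zassenhaus, On the spinor norm, Arch. Math. 13 (1962).
\end{thebibliography}

\end{document}
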